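\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bR}{\mathbb R}\newcommand{\bC}{\mathbb C}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bD}{\mathbb D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Alb}{Alb}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Char}{Char}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Homotopy invariance of the Kodaira dimension]{Homotopy invariance of the Kodaira dimension\\ of varieties of maximal Albanese dimension}
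\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that homotopy equivalent compact K\"ahler manifolds of maximal Albanese dimension have the same Kodaira dimension. We also show that the homotopy type of any compact K\"ahler manifold determines its fiber spaces over varieties of general type and maximal Albanese dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler manifold. It has \emph{maximal Albanese dimension} if its Albanese map is generically finite onto its image. For a fiber space $X\to Y$ with general fiber $F$, Iitaka's inequality
\begin{equation}\label{iitaka}
\kappa(X)\geq\kappa(F)+\kappa(Y)
\end{equation}
was proved by Cao and P\u aun when $X$ is projective and $Y$ is an abelian variety \cite{CP}. It was extended to bases of maximal Albanese dimension in \cite{HPS}, and proofs for an arbitrary base have now been announced \cite{Ope}, \cite{FX}.

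This leaves the other classical question about the Kodaira dimension: to what extent does topology determine it? For surfaces it is a diffeomorphism invariant, as conjectured by Van de Ven \cite{FQ}, but it is not a homeomorphism invariant. From dimension three on, it is not a diffeomorphism invariant either \cite{CL}, \cite{Ras}. Its invariance under symplectic deformation is open; see \cite{Wu} for partial results on threefolds.

We show that for maximal Albanese dimension \emph{the homotopy type is enough, in every dimension}. Put
$$V^0(X)=\{P\in\Pic^0(X): H^0(X,K_X\otimes P)\neq0\},$$
and view $\Pic^0(X)$ as the real torus $H^1(X,\bR)/H^1(X,\bZ)$.

\begin{theorem}\label{main}
Let $h:X'\to X$ be a homotopy equivalence between compact K\"ahler manifolds. If $X$ has maximal Albanese dimension, then so does $X'$, and
$$\kappa(X')=\kappa(X),\qquad V^0(X')=h^*V^0(X).$$
\end{theorem}

Neither manifold is assumed to be minimal or to have a smooth minimal model. The map $h$ need not preserve the orientation, the canonical class or the Hodge structure on $H^1$.

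Theorem \ref{main} is the case $Y=X$ of a statement about fiber spaces. By a \emph{fibration} we mean a dominant meromorphic map with irreducible general fiber. Its base is a compact K\"ahler manifold, taken up to bimeromorphic equivalence.

\begin{theorem}\label{fib}
Let $h:X'\to X$ be a homotopy equivalence between compact K\"ahler manifolds, and let $f:X\dashrightarrow Y$ be a fibration with $Y$ of maximal Albanese dimension. Put $H=h^*f^*H^1(Y,\bR)$.
\begin{enumerate}
\item[(a)] If $Y$ is of general type, then $H$ is a Hodge substructure of $H^1(X',\bR)$.
\item[(b)] If $H$ is a Hodge substructure, there is a unique fibration $f':X'\dashrightarrow Y'$ with $Y'$ of maximal Albanese dimension and $f'^*H^1(Y',\bR)=H$. It satisfies
$$\dim Y'=\dim Y,\qquad\kappa(Y')=\kappa(Y),\qquad f'^*V^0(Y')=h^*f^*V^0(Y).$$
\end{enumerate}
In particular, $h$ induces a bijection between the fibrations of $X$ and those of $X'$ over varieties of general type and maximal Albanese dimension.
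\end{theorem}

For curves, the last assertion is the theorem of Siu and Beauville \cite{Siu}, \cite[Appendix]{Cat}. Catanese extended it to bases with $q(Y)>\dim Y$, which the cohomology ring detects \cite{Cat}. The bases that escape this method are ramified covers of abelian varieties, which may have the same fundamental group as the abelian variety. For an analogous question about derived equivalences, see \cite{CaL}.

\smallskip

Both theorems rest on the fact that the homotopy type counts the components of the fibers of a map to a torus. Let $g:X\to B$ be a holomorphic map to a complex torus, with image $Z$ of dimension $k$. If its general fiber has $d$ connected components, we call
$$\St(g)=d\,[Z]\in H_{2k}(B,\bZ)$$
the \emph{Stein class} of $g$. It is the image of the fundamental class of the Stein factorization, and it is non-zero.

\begin{theorem}\label{stein}
Let $h:X'\to X$ be a homotopy equivalence between compact K\"ahler manifolds. Let $B$ and $B'$ be complex tori with the same underlying real torus. Let $g:X\to B$ and $g':X'\to B'$ be holomorphic maps such that $g'$ is homotopic to $g\circ h$. Then $\dim g'(X')=\dim g(X)$ and $\St(g')=\pm\St(g)$.
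\end{theorem}

We indicate the idea of the proof. Homology determines the line spanned by $\St(g)$, so the problem is to find a scale on this line. A class $z\in H_{2k}(X,\bR)$ defines a Hermitian form on $H^k(X,\bC_\chi)$ for every unitary character $\chi$ of $\pi_1(B)$. On the classes coming from the Stein factorization, this is the intersection form multiplied by a constant, and that constant is exactly the unknown. However, the splitting of a form into positive and negative parts is unaffected by rescaling. As $\chi$ varies, the difference of the two parts is a virtual bundle, and its Chern character in degree $2k$ counts the sheets of the Stein factorization.

Signatures varying over the character torus are the basis of Lusztig's proof of the Novikov conjecture for free abelian groups \cite{Lus}. We use the algebraic form of that result, together with the cobordism theory of self-dual sheaves of Cappell and Shaneson \cite{CS} and Woolf \cite{Woo}. The new step is to apply them to a single perverse summand of $Rg_*\bR_X$. Generic vanishing shows that the homotopy type remembers this summand, although it does not remember the complex structure of $B$. We then pass from Stein classes to the Kodaira dimension through the decomposition of Chen and Jiang \cite{CJ}, \cite{PPS} and a formula of Chen and Hacon \cite{CH}.

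\smallskip

Section 2 recalls the results we need about sheaves on tori. Section 3 contains the auxiliary statements, and the three theorems are proved in Section 4. Section 5 gives some consequences and discusses the limits of the result.

\section{Sheaves on tori: a few known results}

For a real torus $B$ we put $\Char(B)=\Hom(\pi_1(B),\bC^*)$. We identify topologically trivial line bundles with unitary characters. A \emph{coset} is a translate of a closed connected subgroup of a real torus.

\subsection{Jump loci and direct images}
In this subsection $g:X\to B$ is a holomorphic map from a compact K\"ahler manifold to a complex torus.

\begin{theorem}[\cite{GL}, \cite{Ara}, \cite{Wang}]\label{jump}
For all $m$ and $r$, the set
$$\{\chi\in\Char(B):\dim H^m(X,g^*\bC_\chi)\geq r\}$$
is a finite union of unitary translates of subgroups $\Char(B/K)$, where $K\subset B$ is a complex subtorus.
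\end{theorem}

By Saito's decomposition theorem \cite{Sai}, the complex $Rg_*\bR_X$ is the direct sum of its shifted perverse cohomology sheaves, and these are semisimple. They satisfy the following estimate, for which see \cite{Sch} and \cite{PPS}.

\begin{theorem}\label{gv}
If $\cP$ is a perverse cohomology sheaf of $Rg_*\bR_X$, then the set $\{\chi:H^i(B,\cP\otimes\bC_\chi)\neq0\}$ has codimension at least $2|i|$ in $\Char(B)$.
\end{theorem}

\begin{proof}
The dimension of $H^m(X,g^*\bC_\chi)$ is a sum of upper semicontinuous functions of $\chi$, one for each summand. Hence a component of our set is also a component of one of the sets in Theorem \ref{jump}. It has the form $\chi\cdot\Char(B/K)$, and its codimension is $2\dim K$.

The direct image of $\cP\otimes\bC_\chi$ on $B/K$ has perverse amplitude in $[-\dim K,\dim K]$. A perverse sheaf on a complex torus, twisted by a general character, has cohomology only in degree zero \cite{BSS}. Therefore $|i|\leq\dim K$.
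\end{proof}

\begin{theorem}[\cite{CJ}, {\cite[Theorem A]{PPS}}]\label{cj}
There is a finite decomposition
$$g_*K_X\simeq\bigoplus_j\cE_j,\qquad\cE_j=q_j^*\cF_j\otimes L_j.$$
Here $q_j:B\to B_j$ is a quotient torus with connected kernel, $L_j\in\Pic^0(B)$ has finite order, and $\cF_j$ is a non-zero M-regular sheaf with projective support.
\end{theorem}

We use only two standard properties of $\cF_j$. It is ample, and $H^0(\cF_j\otimes P)\neq0$ for every $P\in\Pic^0(B_j)$. By the second property, $\cE_j\otimes P$ has a non-zero section exactly when $P$ belongs to the coset
\begin{equation}\label{Wj}
W_j=L_j^{-1}\otimes q_j^*\Pic^0(B_j).
\end{equation}

\subsection{Witt groups and the Mellin transform}
Let $Z$ be a compact polyhedron with dualizing complex $\bD_Z$. We consider bounded complexes $\cF$ of sheaves of real vector spaces which are constructible for some piecewise linear (PL) triangulation. A \emph{form of dimension $m$} on $\cF$ is a symmetric pairing $\cF\otimes\cF\to\bD_Z[-m]$. It is \emph{non-degenerate} if it identifies $\cF[m]$ with the Verdier dual of $\cF$.

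Let $\mathbb W_m(Z)$ be the Witt group of non-degenerate forms of dimension $m$, in the sense of Balmer \cite{Bal}. It depends only on $m$ modulo $4$. The constant sheaf on a closed oriented $m$-dimensional submanifold defines an element of it.

\begin{theorem}[\cite{Woo}]\label{woolf}
The groups $\mathbb W_*$, with direct images under PL maps, form a generalized homology theory on compact polyhedra. The group $\mathbb W_m(\mathrm{pt})$ is $\bZ$, by the signature, if $4$ divides $m$, and it is zero otherwise.
\end{theorem}

Let $T=\bR^r/\bZ^r$, and let $\Lambda=\bR[\bZ^r]$ with the involution that inverts the group elements. The universal cover of $T$ gives a local system $\cL$ of free $\Lambda$-modules of rank one, with a canonical Hermitian form. The \emph{Mellin transform}
$$\Phi(\cF)=R\Gamma(T,\cF\otimes\cL)$$
is a perfect complex of $\Lambda$-modules. Its derived fiber at $\chi\in\Char(T)$ is $R\Gamma(T,\cF\otimes\bC_\chi)$.

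Write $C^\dagger$ for $R\Hom_\Lambda(C,\Lambda)$, twisted by the involution. By Poincar\'e--Verdier duality, $\Phi$ carries Verdier duality to $\dagger$. It therefore carries forms to forms and induces homomorphisms
\begin{equation}\label{assembly}
\Phi:\mathbb W_m(T)\longrightarrow L^m(\Lambda).
\end{equation}
The target is the Witt group of perfect complexes. It agrees with the symmetric $L$-group because $2$ is invertible \cite{Bal}.

For $J\subset\{1,\dots,r\}$ let $T_J\subset T$ be the coordinate subtorus. The image of its class under \eqref{assembly} is its symmetric signature. The splitting theorem for Laurent extensions gives the following.

\begin{theorem}[\cite{Sha}, \cite{Ran}, \cite{MR}; see also \cite{Lus}]\label{laurent}
The symmetric signatures of the tori $T_J$ with $|J|\equiv m\pmod4$ are linearly independent in $L^m(\Lambda)\otimes\bQ$.
\end{theorem}

\section{Some auxiliary results}

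\subsection{Forms and their Mellin transforms}
Call a perfect complex $C$ of $\Lambda$-modules \emph{narrow} if, for every prime ideal $\mathfrak p$,
$$H^i\big(C\otimes^L k(\mathfrak p)\big)=0\qquad\text{whenever }2|i|>\operatorname{ht}\mathfrak p.$$
This condition is stable under $\dagger$, and it refers to no complex structure. By Theorem \ref{gv}, the Mellin transform of a perverse cohomology sheaf of $Rg_*\bR_X$ is narrow.

\begin{lemma}\label{ext}
If $C$ and $C'$ are narrow, then $\Hom(C,C'[j])=0$ for $j<0$.
\end{lemma}

\begin{proof}
Put $E=R\Hom(C,C')$, and assume $E\neq0$. Let $j$ be the least integer with $H^j(E)\neq0$. Choose an associated prime $\mathfrak p$ of this module, and let $c$ be its height. Then the local cohomology group $H^j_{\mathfrak p}(E_{\mathfrak p})$ is non-zero.

By narrowness, $E\otimes^Lk(\mathfrak p)$ lies in degrees at least $-c$, and so does the minimal free complex representing $E_{\mathfrak p}$. The local cohomology of the regular local ring $\Lambda_{\mathfrak p}$ is concentrated in degree $c$. Hence $R\Gamma_{\mathfrak p}(E_{\mathfrak p})$ lies in non-negative degrees, and $j\geq0$.
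\end{proof}

An \emph{isometry} between $\beta:M\to M^\dagger$ and $\beta':M'\to M'^\dagger$ is an isomorphism $u:M\to M'$ with $\beta=u^\dagger\beta'u$. The forms may be degenerate.

\begin{lemma}\label{block}
Let $M=\bigoplus C_j[-j]$ and $M'=\bigoplus C'_j[-j]$ be finite sums, with all $C_j$ and $C'_j$ narrow. Suppose that $M$ and $M'$ carry isometric forms $\beta$ and $\beta'$. Assume that $C_0=I\oplus N$ and that $\beta|_{C_0}=b\oplus0$ with $b$ invertible, and make the same assumption on $C'_0=I'\oplus N'$. Then $(I,b)$ and $(I',b')$ are isometric.
\end{lemma}

\begin{proof}
A morphism $u$ between two such sums has components $u_{lj}\in\Hom(C_j,C'_l[j-l])$. They vanish for $l>j$, by Lemma \ref{ext}. Consequently $(vu)_{00}=v_{00}u_{00}$. The duals $M^\dagger$ and $M'^\dagger$ are sums of the same kind, and $(u^\dagger)_{00}=(u_{00})^\dagger$. An isometry $u$ therefore gives an isometry $w=u_{00}:C_0\to C'_0$.

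The morphism $(b'\oplus0)w=(w^\dagger)^{-1}(b\oplus0)$ vanishes on $N$. Since $b'$ is invertible, the component $N\to I'$ of $w$ is zero. The same holds for $w^{-1}$. Thus the component $I\to I'$ of $w$ is invertible, and it is the required isometry.
\end{proof}

Next we attach local signatures to a non-degenerate form $\cF$ of dimension $m$ on $T$. Let $|J|\equiv m\pmod4$, and let $\pr_J:T\to T_J$ be the projection. Outside a nowhere dense subpolyhedron of $T_J$, the complex $R\pr_{J*}\cF$ has locally constant cohomology. Its stalk at such a point $y$ carries a non-degenerate form of dimension $m-|J|$, whose signature we denote by $s_J(\cF)(y)$.

We identify two functions that agree on a dense open set. A relation in the Witt group involves only finitely many complexes, so $s_J$ is a homomorphism from $\mathbb W_m(T)$ to a torsion-free group.

\begin{proposition}\label{novikov}
If two non-degenerate forms $\cF$ and $\cF'$ of dimension $m$ on $T$ have isometric Mellin transforms, then $s_J(\cF)=s_J(\cF')$ for all $J$ as above.
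\end{proposition}

\begin{proof}
By Theorem \ref{woolf}, the space $\mathbb W_m(T)\otimes\bQ$ has the same dimension as $\bigoplus_iH_{m+4i}(T,\bQ)$. This is the number of subsets $J$ with $|J|\equiv m\pmod4$. By Theorem \ref{laurent}, the image of \eqref{assembly} has at least that rank. So \eqref{assembly} is rationally injective, and $[\cF]-[\cF']$ is torsion.
\end{proof}

\subsection{The cosets attached to the canonical bundle}
Let $Y$ be a compact K\"ahler manifold of maximal Albanese dimension, let $k=\dim Y$, and let $a:Y\to A$ be its Albanese map. Apply Theorem \ref{cj} to $a$. The sheaf $a_*K_Y$ is torsion-free on $a(Y)$, of rank $\deg a$. Hence every $\cE_j$ has support $a(Y)$, and $a(Y)$ is invariant under $\ker q_j$.

With $W_j$ as in \eqref{Wj}, we have $V^0(Y)=\bigcup_jW_j$. For a coset $W\subset\Pic^0(Y)$ we put
$$\mu_Y(W)=\frac1{\deg a}\sum_{j:\,W_j=W}\rank\cE_j.$$
These numbers add up to $1$, and $\mu_Y(W)>0$ exactly when $W$ is one of the $W_j$.

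Let $K\subset A$ be a complex subtorus with $a(Y)+K=a(Y)$. A component $G$ of a general fiber of $Y\to A/K$ maps generically finitely onto a translate of $K$. We denote the degree of this map by $e(K)$.

\begin{proposition}\label{count}
\emph{(a)} For $K$ as above and $Q\in\Pic^0(Y)$ of finite order,
\begin{equation}\label{formula}
\sum_{W\subset Q\otimes\Pic^0(A/K)}\mu_Y(W)=
\begin{cases}1/e(K)&\text{if $Q|_G$ is trivial,}\\0&\text{otherwise.}\end{cases}
\end{equation}
\emph{(b)} If $K_0$ is the identity component of $\bigcap_j\ker q_j$, then $\kappa(Y)=k-\dim K_0$.
\end{proposition}

For projective $Y$, part (b) is due to Chen and Hacon \cite{CH}. We include a proof which covers the K\"ahler case.

\begin{proof}
(a) Let $\pi:A\to A/K$ be the projection and $l=\dim K$. Since $R^ia_*K_Y=0$ for $i>0$,
$$R^l(\pi a)_*(K_Y\otimes Q)=\bigoplus_jR^l\pi_*(\cE_j\otimes Q).$$
We compare the fibers of the two sides at a general point $y\in\pi a(Y)$. The manifold $(\pi a)^{-1}(y)$ has $\deg a/e(K)$ components. They belong to one connected smooth family, so $Q$ is trivial on all of them or on none. By Serre duality, the fiber of the left side has dimension $\deg a/e(K)$ in the first case and $0$ in the second.

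On the right, the fiber of the $j$-th term is dual to the space of morphisms $(\cE_j\otimes Q)|_{\pi^{-1}(y)}\to\mathcal O$. Suppose first that $q_j(K)=0$. This space then has dimension $\rank\cE_j$ if $L_j\otimes Q$ is trivial on $K$, and it is zero otherwise.

Suppose now that $q_j(K)\neq0$. By adjunction, a non-zero morphism would give a non-zero map from $\cF_j$ to a topologically trivial line bundle on $q_j(\pi^{-1}(y))$. This variety is projective and has positive dimension. Restricting the map to a general curve contradicts the ampleness of $\cF_j$.

Thus the $j$-th term contributes $\rank\cE_j$ if $W_j\subset Q\otimes\Pic^0(A/K)$, and nothing otherwise. This proves \eqref{formula}.

(b) Take $K=K_0$. Each $W_j$ lies in one torsion translate of $\Pic^0(A/K_0)$. Summing \eqref{formula} over these translates, we find $e(K_0)$ distinct elements of $\Pic^0(K_0)$ which become trivial on $G$. So the image of $\pi_1(G)$ in $\pi_1(K_0)$ has index at least $e(K_0)$. It follows that $G$ is bimeromorphic to an \'etale cover of $K_0$. Easy addition gives $\kappa(Y)\leq k-\dim K_0$.

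For the opposite inequality, note that $\kappa(Y)\geq0$. We may assume that the Iitaka fibration is holomorphic. Fix $j$, let $N$ be the order of $L_j$, and let $P$ generate a dense subgroup of $q_j^*\Pic^0(B_j)$. Choose non-zero sections
$$\sigma_i\in H^0(Y,K_Y\otimes L_j^{-1}\otimes P^i),\qquad i\in\bZ.$$
None of them vanishes identically on a very general Iitaka fiber $G'$. Since $\kappa(G')=0$, the restrictions of the forms $(\sigma_i\sigma_{-i})^N$ to $G'$ are all proportional. The divisors of the $\sigma_i|_{G'}$ therefore lie in a finite set, and $P|_{G'}$ is torsion. By the choice of $P$, the map $q_ja$ is constant on $G'$. This holds for every $j$, so $\dim G'\leq\dim K_0$.
\end{proof}

The last lemma shows that the cosets $W_j$ remain complex when the complex structure changes. Recall that a fibration $X\dashrightarrow Y$ embeds $\Pic^0(Y)$ in $\Pic^0(X)$.

\begin{lemma}\label{complex}
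In the situation of Theorem \ref{fib}, each coset $h^*W_j$ is a translate of a complex subtorus of $\Pic^0(X')$.
\end{lemma}

\begin{proof}
Let $r$ be the minimum of $\dim H^k(X,\bC_P)$ on $W_j$, and put
$$\Sigma=\{P\in\Pic^0(X):\dim H^k(X,\bC_P)\geq r\}.$$
The set $h^*\Sigma$ is the corresponding locus for $X'$. By Theorem \ref{jump}, the maximal cosets contained in $\Sigma$ are therefore complex for both structures. Let $W$ be one of them containing $W_j$. It suffices to prove that $W=W_j$.

Choose $P\in W_j$ at which the minimum $r$ is attained. Near $P$ in $W$, the upper semicontinuous functions $h^q(X,\Omega^p_X\otimes\,\cdot\,)$ with $p+q=k$ have constant sum, so each of them is constant. In particular, $h^0(X,\Omega_X^k\otimes\,\cdot\,)$ is constant near $P$ in $W$. This property is bimeromorphically invariant, so we may now assume that $f$ is holomorphic. Let $n=\dim X$, and let $\omega$ be a K\"ahler form on $X$.

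We claim that $W\subset\Pic^0(Y)$. This is clear if $k=n$, so assume $k<n$. Let $\sigma$ be the pull-back of a non-zero section of $K_Y\otimes P$. Let $\eta$ be a holomorphic one-form such that $\overline\eta$ is tangent to $W$. The section $\sigma$ deforms along $W$, so its first order obstruction $[\overline\eta\wedge\sigma]\in H^1(X,\Omega_X^k\otimes P)$ vanishes. By Stokes' formula,
$$\int_X\eta\wedge\sigma\wedge\overline{\eta\wedge\sigma}\wedge\omega^{n-k-1}=0,$$
whence $\eta\wedge\sigma=0$. Thus $\eta$ vanishes on the general fiber of $f$ and comes from $Y$. The claim follows.

Push-forward of currents defines a morphism of sheaves
$$f_*\Omega_X^k\longrightarrow K_Y,\qquad\tau\longmapsto f_*(\tau\wedge\omega^{n-k}).$$
Up to a positive constant, it is a left inverse of pull-back. Hence, on $\Pic^0(Y)$, the function $h^0(X,\Omega_X^k\otimes\,\cdot\,)$ is the sum of $h^0(A,\cE_j\otimes\,\cdot\,)$ and another upper semicontinuous function. So $h^0(A,\cE_j\otimes\,\cdot\,)$ is constant and positive near $P$ in $W$. This forces $W=W_j$.
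\end{proof}

\section{Proof of the main theorems}

\subsection{The Stein class}

\begin{proof}[Proof of Theorem \ref{stein}]
Let $Z=g(X)$ and $k=\dim Z$, and let $F$ be one of the $d$ components of a general fiber of $g$. These components are general fibers of the Stein factorization, so they are homologous. For $z\in H_{2k}(X,\bR)$ we have
\begin{equation}\label{push}
g_*z=(z\cdot F)\,\St(g).
\end{equation}
Both $[F]$ and $\St(g)$ are non-zero. Hence $2k$ is the largest degree in which $g_*$ is non-zero on real homology, and $\dim g'(X')=k$.

Choose $z$ with $g_*z\neq0$, and put $z'=h_*^{-1}z$. Formula \eqref{push} for $g$ and $g'$ shows that $z\cdot F$ and $z'\cdot F'$ are both non-zero. We fix an isomorphism $\pi_1(B)=\pi_1(B')\simeq\bZ^r$ and use it to define Mellin transforms on $B$ and on $B'$.

\smallskip
\noindent\emph{Step 1: a self-dual perverse sheaf.}
The class $z$ is a morphism $\bR_X\to\bD_X[-2k]$, that is, a form of dimension $2k$ on $\bR_X$. It pushes forward to a form on $Rg_*\bR_X$. Choose a decomposition
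\begin{equation}\label{dec}
Rg_*\bR_X[k]\simeq\bigoplus_j\cP_j[-j]
\end{equation}
with each $\cP_j$ perverse and semisimple. The form restricts to a $(-1)^k$-symmetric morphism from $\cP_0$ to its Verdier dual. Let $\cN$ be its kernel, and write $\cP_0=\cI\oplus\cN$.

By symmetry, this morphism has the shape $b\oplus0$. The morphism $b$ is injective, and $\cI$ has the same length as its dual, so $b$ is invertible. Thus $\cI[-k]$ carries a non-degenerate form of dimension $2k$, and it is supported on $Z$.

Let $Z^\circ\subset Z$ be a smooth dense Zariski open subset over which $g$ is a submersion. On $Z^\circ$ we have $\cP_0[-k]=g_*\bR_X$. The stalk of this local system has a basis indexed by the $d$ components of the fiber. In this basis, and for the complex orientation of $Z^\circ$, the matrix of the form is
\begin{equation}\label{definite}
(z\cdot F)\,\mathrm{Id}_d.
\end{equation}
In particular $\cI=\cP_0$ on $Z^\circ$. We define $(\cI',b')$ on $B'$ in the same way, using $z'$.

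\smallskip
\noindent\emph{Step 2: its Mellin transform is a homotopy invariant.}
By the projection formula, $\Phi(Rg_*\bR_X)=R\Gamma(X,g^*\cL)$. The form on this complex is the cup product, followed by the Hermitian form of $\cL$ and by evaluation on $z$.

A homotopy between $g\circ h$ and $g'$ identifies $h^*g^*\cL$ with $g'^*\cL$ as Hermitian local systems. Since $h_*z'=z$, the naturality of the cup product gives an isometry
$$h^*:\Phi(Rg_*\bR_X[k])\longrightarrow\Phi(Rg'_*\bR_{X'}[k]).$$
By \eqref{dec} and Theorem \ref{gv}, both sides are sums of shifted narrow complexes. Lemma \ref{block} now shows that $\Phi(\cI,b)$ and $\Phi(\cI',b')$ are isometric.

\smallskip
\noindent\emph{Step 3: counting the sheets.}
Triangulate $B$ so that $Z$ and $Z\setminus Z^\circ$ are subcomplexes and $\cI$ is constructible. Let $u:B\to T$ be a PL map inducing the chosen isomorphism of fundamental groups, and put $\cF=Ru_*\cI[-k]$. This is a non-degenerate form on $T$, with the same Mellin transform as $\cI[-k]$. Define $u'$ and $\cF'$ similarly. Step 2 and Proposition \ref{novikov} give
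\begin{equation}\label{sJ}
s_J(\cF)=s_J(\cF')\qquad\text{for }|J|=2k.
\end{equation}

A general point $y\in T_J$ has finitely many preimages in $Z$ under $\pr_J\circ u$. They lie in $Z^\circ$, and the map is a local homeomorphism at each of them. By \eqref{definite}, each preimage contributes $\operatorname{sign}(z\cdot F)\,d$ times its local degree to $s_J(\cF)(y)$. Let $\xi_J\in H^{2k}(B,\bZ)$ be the pull-back of the orientation class of $T_J$. We obtain
$$s_J(\cF)=\operatorname{sign}(z\cdot F)\,\langle\xi_J,\St(g)\rangle.$$
In contrast with \eqref{push}, the absolute value of $z\cdot F$ has disappeared. The classes $\xi_J$ form a basis of $H^{2k}(B,\bZ)$, so \eqref{sJ} gives $\St(g')=\pm\St(g)$.
\end{proof}

\subsection{The Kodaira dimension}

\begin{proof}[Proof of Theorem \ref{fib}]
We use $h^*$ to identify $\Pic^0(X)$ and $\Pic^0(X')$ as real tori. Let $k=\dim Y$, and let $a:Y\to A$ be the Albanese map. The map $g=a\circ f$ is holomorphic, and $Y$ is bimeromorphic to its Stein factorization.

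(a) If $Y$ is of general type, then $K_0=0$ by Proposition \ref{count}(b). This means that the subgroups parallel to the cosets $W_j$ generate $\Pic^0(Y)$. They are complex for $X'$ by Lemma \ref{complex}, and hence so is $\Pic^0(Y)$.

(b) The hypothesis gives a second complex structure $A'$ on $A$ and a holomorphic map $g':X'\to A'$ homotopic to $g\circ h$. Let $Y'$ be a K\"ahler resolution of its Stein factorization. It has maximal Albanese dimension, and $\dim Y'=k$ by Theorem \ref{stein}.

Let $F$ be a general fiber of the Stein factorization of $g$. Its class spans $g^*H^{2k}(A,\bR)$. A holomorphic one-form $\eta$ on $X$ comes from $Y$ if and only if $\eta|_F=0$. This is equivalent to $[\eta]\cup[F]=0$, as one sees by integrating $\eta\wedge\overline\eta$ over $F$ against a power of a K\"ahler form.

So $H^1(Y,\bR)$ is the annihilator of $g^*H^{2k}(A,\bR)$ in $H^1(X,\bR)$, and the same description holds for $Y'$. Therefore $\Pic^0(Y')=\Pic^0(Y)$ and $\Alb(Y')=A'$. Any fibration with the properties in (b) is the Stein factorization of $g'$, which proves uniqueness.

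It remains to show that
\begin{equation}\label{mu}
\mu_Y=\mu_{Y'}.
\end{equation}
Indeed, the cosets on which $\mu_Y$ is positive determine $V^0(Y)$, which is their union. They also determine $\kappa(Y)$, by Proposition \ref{count}(b).

Let $\mathcal W$ be the finite set of cosets on which $\mu_Y$ or $\mu_{Y'}$ is positive. Fix an element $Q\otimes\Pic^0(A/K)$ of $\mathcal W$, with $Q$ of finite order. By Lemma \ref{complex}, applied to $f$ or to $f'$, the subtorus $K$ is complex for both structures.

Let $l=\dim K$, and let $\pi:A\to A/K$ be the projection. The Albanese image of $Y$ is $K$-invariant exactly when $\pi g(X)$ has dimension $k-l$, and similarly for $Y'$. This holds on one side by the choice of $\mathcal W$, and hence on both by Theorem \ref{stein}. So \eqref{formula} applies to $Y$ and to $Y'$. We check that its right side is the same in both cases.

\smallskip
\noindent\emph{The degree $e(K)$.}
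Choose $\tau\in H^{2l}(A,\bR)$ with $\int_K\tau=1$. For $\xi\in H^{2k-2l}(A/K,\bR)$, integration over the fibers gives
$$\langle\pi^*\xi\cup\tau,\St(g)\rangle=e(K)\,\langle\xi,\St(\pi g)\rangle.$$
When we pass to $X'$, the two Stein classes and the orientation of $K$ change at most by signs. Since $\St(\pi g)\neq0$ and degrees are positive, $e(K)$ is unchanged.

\smallskip
\noindent\emph{The triviality of $Q|_G$.}
A component of a general fiber of $\pi g$ dominates a component $G$ of a general fiber of $\pi a$, with irreducible general fiber. So $Q$ is trivial on one if and only if it is trivial on the other.

Let $N$ be the order of $Q$, and let $c:\widehat X\to X$ be the cyclic \'etale cover it defines. Then $Q|_G$ is trivial exactly when this cover splits over the general fibers of $\pi g$, that is, when
$$\St(\pi gc)=N\,\St(\pi g).$$
The map $h$ lifts to a homotopy equivalence between the two cyclic covers. By Theorem \ref{stein}, the condition holds for $X$ if and only if it holds for $X'$.

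\smallskip
We have shown that $\sum_{W\subset W_0}\mu_Y(W)=\sum_{W\subset W_0}\mu_{Y'}(W)$ for every $W_0\in\mathcal W$. Induction on the dimension of $W_0$ gives \eqref{mu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{fib}(b) to the identity of $X$, for which $H=H^1(X',\bR)$. Then $\dim Y'=\dim X'$, so $f'$ is bimeromorphic.
\end{proof}

\section{Further results and remarks}

Theorem \ref{main} extends at once to manifolds which have a finite \'etale cover of maximal Albanese dimension. We record three other consequences. The first shows that, for the Albanese map, the hypothesis of the main theorem of \cite{CP} is topological.

\begin{corollary}
Among compact K\"ahler manifolds, having a surjective Albanese map with connected fibers is a homotopy invariant property.
\end{corollary}

\begin{proof}
The property says that the Stein class of the Albanese map generates the top homology group of the Albanese torus. Apply Theorem \ref{stein}.
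\end{proof}

A manifold of maximal Albanese dimension satisfies $\chi(K_X)\geq0$. Equality can hold even when $X$ is of general type \cite{EL}.

\begin{corollary}
Among compact K\"ahler manifolds of maximal Albanese dimension, the vanishing of $\chi(K_X)$ is a homotopy invariant property.
\end{corollary}

\begin{proof}
By generic vanishing, $\chi(K_X)>0$ if and only if $V^0(X)=\Pic^0(X)$. Apply Theorem \ref{main}.
\end{proof}

When the Albanese dimension is not maximal, \eqref{iitaka} still gives a bound which holds throughout the homotopy type.

\begin{corollary}
Let $X$ be a compact K\"ahler manifold, and let $Y$ be a resolution of the Stein factorization of its Albanese map. Then $\kappa(Y)$ is a homotopy invariant of $X$. Every projective manifold $X'$ homotopy equivalent to $X$ satisfies $\kappa(X')=-\infty$ or $\kappa(X')\geq\kappa(Y)$.
\end{corollary}

\begin{proof}
Theorem \ref{fib}(b) applies with $H=H^1(X',\bR)$ and gives the first assertion. If $\kappa(X')\geq0$, the general fiber of $X'\dashrightarrow Y'$ has non-negative Kodaira dimension. The second assertion then follows from \eqref{iitaka}, in the case proved in \cite{CP} and \cite{HPS}.
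\end{proof}

\begin{remark}
Theorem \ref{main} fails when the Albanese fibers have dimension two. The Barlow surface is homeomorphic to the blow-up of $\mathbb P^2$ at eight points. The products of these surfaces with an abelian variety have Kodaira dimensions $2$ and $-\infty$. The homotopy type also cannot be replaced by the rational cohomology ring, since there are rational cohomology tori of positive Kodaira dimension \cite{DJL}.
\end{remark}

\begin{remark}
Our argument does not decide the case of one-dimensional Albanese fibers. Nor does it determine the individual plurigenera. It uses only the generic rank of the sheaf $\cI$, whereas the finer invariants of $\cI$ also receive contributions from exceptional loci.
\end{remark}

\end{document}
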